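\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\qed}{\hfill\rule{1.1ex}{1.1ex}\medbreak}
\newenvironment{proof}{\medskip\noindent{\it Proof:\/} }{\qed}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BE}{\mathbb E}
\newcommand{\BH}{\mathbb H}
\newcommand{\CR}{\mathcal C}
\newcommand{\I}{{\rm i}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\bz}{{\bf z}}
\newcommand{\bu}{{\bf u}}
\newcommand{\Ltac}{\mathbb L^{\rm dTac}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

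\title{Joint distributions and universality of the discrete tacnode process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
The discrete tacnode process describes random lozenge tilings of a hexagon between two opposite cuts. We find its joint distribution along an arbitrary set of lines, which solves a problem of Adler and van Moerbeke. We then prove universality. For any planar domain with two such cuts of macroscopic size, every non-degenerate scaling limit is this process or a one-parameter asymmetric deformation of it. The convergence holds as a local limit theorem with optimal rate, uniformly in the domain. The main tool is a concentration inequality derived from the KP equation.
\end{abstract}

\section{The discrete tacnode process and main results}

In a random lozenge tiling of a large region, the tiles freeze near parts of the boundary and remain disordered elsewhere. Along the curve separating the two phases, the fluctuations follow a small number of laws, which should not depend on the shape of the region. At a {\em turning point}, where the curve touches a side, the law is the GUE-minor process. This was found for solvable shapes in \cite{JN,OR}, for trapezoids in \cite{GP,No}, and for general simply connected domains by Aggarwal and Gorin \cite{AG}.

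Cuts in two opposite sides of a hexagon can bring two turning points face to face across a narrow strip. Adler, Johansson and van Moerbeke \cite{AJvM1,AJvM2} showed that the tiles there are governed by the {\em discrete tacnode kernel} $\Ltac$. It depends on the width $\rho$ of the strip, on the number $r$ of paths of tiles crossing it, and on a real number $\beta$. The kernel also appears for domino tilings \cite{ACJvM,AJvM3}, and it is expected to be universal for doubly interlacing patterns \cite{AvM3}. To our knowledge it has been obtained only for these solvable shapes.

Adler and van Moerbeke \cite[Theorem 1.2]{AvM2} deduced from the kernel the distribution of the tiles along one line, and along two lines which lie both in the strip or both on one side of it. They left the other positions of the two lines as an open problem \cite[Remark 1]{AvM2}. For $\rho=r$, they had earlier found the full joint law in terms of two coupled GUE-matrices \cite{AvM1}; formula (\ref{pk}) below extends their product formula.

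This paper treats any number of lines in any position, and then replaces the hexagon by an arbitrary domain.

\medbreak
\noindent{\em The geometry.} We use the triangular lattice with vertices $(\tau,x)$, $\tau\in\BZ$, $x\in\BZ+\frac\tau2$, and edge directions $(0,1)$ and $(1,\pm\frac12)$. The vertical line with abscissa $\tau$ is {\em level} $\tau$. A lozenge is {\em blue} if its two triangles share a vertical edge, and we mark its center with a {\em dot}. Dots on level $\tau$ thus lie in $\BZ+\frac{\tau+1}2$. A {\em domain} is any finite union of lattice triangles. It may have holes, and it may have slits which no tile can cross.

Given integers $N,h\ge1$, $\rho\ge0$ and $0\le d_\pm\le N$, the {\em neck} is the union of two trapezoids and a strip:
\begin{equation}\label{neck}
\begin{aligned}
T_-&=\{-h\le\tau\le0,\ \ \tfrac\tau2\le x\le N-d_--\tfrac\tau2\},\\
\{\rho\}&=\{0\le\tau\le\rho,\ \ \tfrac\tau2\le x\le N+\tfrac\tau2\},\\
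T_+&=\{\rho\le\tau\le\rho+h,\ \ d_++\rho-\tfrac\tau2\le x\le N+\tfrac\tau2\}.
\end{aligned}
\end{equation}
The points $(0,N-d_-)$ and $(\rho,d_++\frac\rho2)$ are the tips of the two cuts. Let $I_\pm$ be the long vertical side of $T_\pm$. A domain $\bf P$ {\em has a neck} if it contains this polygon, with no slit inside it, and tiles can cross the boundary of the polygon only through $I_-$ and $I_+$. Nothing is assumed about the rest of $\bf P$.

All vectors are written in increasing order. We write $\bx\prec\by$ for $x_1<y_1<\dots<x_j<y_j$ if the sizes are equal, and for $y_1<x_1<\dots<x_j<y_{j+1}$ if $\by$ has one more entry. By Lemma \ref{lem:exact}, the dots $\bz^{(\tau)}$ in the neck are {\em doubly interlacing}: for some $r\ge0$,
\begin{equation}\label{inter}
\begin{gathered}
\dots\succ\bz^{(-1)}\succ\bz^{(0)}\prec\bz^{(1)}\prec\dots\prec\bz^{(\rho)}\prec\bz^{(\rho+1)}\prec\dots,\\
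\bz^{(\tau)}\in\BR^{\nu_\tau},\qquad \nu_\tau:=r+{\rm dist}(\tau,[0,\rho]).
\end{gathered}
\end{equation}
If $\bf P$ has holes, $r$ may depend on the tiling. We fix a value that occurs, and let $\BP$ be the uniform measure on the tilings with this value.

The basic example is the {\em hexagon with cuts} of \cite{AvM2}. Let $b=d+r$, $N=b+c$ and $n_1-m_1=m_2-n_2=\rho-r$. Take the hexagon
$$-m_1-d\le\tau\le m_2+b,\qquad 0\le x-\tfrac\tau2\le N,\qquad r-m_1\le x+\tfrac\tau2\le N+m_2,$$
and remove from its sides $x-\frac\tau2=N$ and $x-\frac\tau2=0$ the triangles of size $d$ with tips $(0,N-d)$ and $(\rho,d+\frac\rho2)$. This domain has a neck with $d_\pm=d$ and $h=\min(d,m_1-r,n_2-r)$. The coordinates $(\eta,\xi)$ of \cite{AvM2} are related to ours by $\tau=\eta-m_1$ and $x=N-\frac12(\xi+m_1)$.

\begin{proposition}[\cite{AJvM1,AJvM2}]\label{prop:AJvM}
Fix $r,\rho$, real numbers $\beta_i,\gamma_i$, and $1<\kappa<3$. Put $\beta=-\beta_1-\beta_2$ and $a=2\sqrt{\kappa/(\kappa-1)}$. Let $d\to\infty$, with
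\begin{equation}\label{scal}
c=\kappa d,\quad m_i=\tfrac{\kappa+1}{\kappa-1}\bigl(d+\tfrac a2\beta_i\sqrt d+\gamma_i\bigr),\quad
x=\tfrac{N+1}2-\tfrac{\kappa+1}{2a}(\theta+\beta_2)\sqrt d .
\end{equation}
The dots of the hexagon with cuts form a determinantal process. In the variables $(\tau,\theta)$, its kernel converges, after conjugation, to $\Ltac(\tau_1,\theta_1;\tau_2,\theta_2)$.
\end{proposition}

The formula for $\Ltac$ is given in \cite[Proposition 1.1]{AvM2} and will not be needed. We use Proposition \ref{prop:AJvM} only to recognize this kernel among our limits.

\medbreak
\noindent{\em The limit laws.} Let $\Delta_j(\bx)=\prod_{i<l}(x_l-x_i)$. For $\sigma>0$, set
$$g_j(\bx;\mu,\sigma)=\frac{\Delta_j(\bx)}{\sigma^{j(j-1)}}\prod_{i=1}^j\frac{e^{-(x_i-\mu)^2/2\sigma^2}}{\sigma\sqrt{2\pi}},\qquad
\Psi_m(x;\sigma)=\int_{1+\I\BR}\frac{e^{\sigma^2w^2/2+xw}}{w^m}\frac{dw}{2\pi\I}.$$
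Thus $\Psi_0$ is a Gaussian density, and $\Psi_m'=\Psi_{m-1}$ and $\Psi_m(-\infty)=0$ for all $m\in\BZ$. Empty products and determinants equal $1$. Given $\mu_\pm\in\BR$, $\sigma_\pm>0$ and $k\ge1$, define for $\bz=(\bz^{(-k)},\dots,\bz^{(\rho+k)})$
\begin{equation}\label{pk}
{\sf p}_k(\bz)=\frac1Z\,g_{r+k}(\bz^{(-k)};\mu_-,\sigma_-)\,g_{r+k}(\bz^{(\rho+k)};\mu_+,\sigma_+)
\end{equation}
if $\bz$ satisfies (\ref{inter}), and ${\sf p}_k(\bz)=0$ otherwise. Here
$$Z=\Bigl|\det\Bigl(\Psi_{\rho+2-i-j}\bigl(\mu_+-\mu_-;(\sigma_-^2+\sigma_+^2)^{1/2}\bigr)\Bigr)_{1\le i,j\le r}\Bigr|.$$
For $\bx\in\BR^{\nu_\tau}$, writing $\Psi_m=\Psi_m(\cdot\,;\sigma)$, put
$$F_\tau(\bx;\sigma)=\begin{cases}
\bigl|\det\bigl(\Psi_0(x_i),\dots,\Psi_{1-\nu_\tau}(x_i)\bigr)_{1\le i\le\nu_\tau}\bigr|,&\tau\le0,\\[2mm]
\bigl|\det\bigl((x_i^l/l!)_{0\le l<\tau-\rho},\,\Psi_\tau(x_i),\dots,\Psi_{\tau-r+1}(x_i)\bigr)_{1\le i\le\nu_\tau}\bigr|,&\tau\ge0.
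\end{cases}$$
Finally, $\CR(\tau_1,\bx;\tau_2,\by)$ is the polytope of all $(\bz^{(\tau)})_{\tau_1<\tau<\tau_2}$ which satisfy (\ref{inter}) together with $\bz^{(\tau_1)}=\bx$ and $\bz^{(\tau_2)}=\by$. For adjacent levels, its volume means the indicator of interlacing. Lemma \ref{lem:vol} expresses the volume as a single determinant in all cases.

\begin{theorem}\label{th:joint}
The ${\sf p}_k$ are consistent probability densities, and so define a law $\BQ_{r,\rho}(\mu_\pm,\sigma_\pm)$ on doubly interlacing arrays. For any $L\ge1$ and any integers $\tau_1<\dots<\tau_L$, the joint density of these levels at $(\bx^1,\dots,\bx^L)$ equals
\begin{equation}\label{joint}
\frac1Z\,F_{\tau_1}(\bx^1-\mu_-;\sigma_-)\,F_{\rho-\tau_L}(\mu_+-\bx^L;\sigma_+)\prod_{j=1}^{L-1}\Vol\CR(\tau_j,\bx^j;\tau_{j+1},\bx^{j+1}).
\end{equation}
In the variable $-\theta/2$, the determinantal process with kernel $\Ltac$ has the law $\BQ_{r,\rho}$ with $\mu_-=-\beta/2$, $\mu_+=0$ and $\sigma_-^2=\sigma_+^2=\frac12$.
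\end{theorem}

To attach parameters to a general domain $\bf P$, we {\em open} its neck. Remove the strip (cut the neck along level $0$ if $\rho=0$), and prolong each of $T_\pm$ by $r$ columns beyond its short side, following its oblique sides. The two added pieces are regarded as disjoint. Call the result ${\bf P}^\circ$. Its dual graph is planar, since each prolonged trapezoid can be compressed into the original one. In every tiling of ${\bf P}^\circ$, the level next to the new short side of $T_\pm$ carries exactly one dot. We set
\begin{equation}\label{param}
\mu_\pm,\ \sigma_\pm^2:=\mbox{mean and variance of this dot in a uniform tiling of }{\bf P}^\circ.
\end{equation}
So $\mu_-$ and $\mu_+$ are the two turning points in the absence of interaction. The main result is the following.

\begin{theorem}\label{th:univ}
Fix $r,\rho\ge0$ and $K\ge1$, and consider domains having a neck with $N\le Kh$.

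{\rm(i)} For all $k,p\ge1$ there is a constant $C=C(r,\rho,K,k,p)$ with the following property. Suppose that the parameters (\ref{param}) satisfy
$$\sigma:=\sigma_+\ge C,\qquad K^{-1}\le\sigma_-/\sigma\le K,\qquad|\mu_+-\mu_-|\le K\sigma .$$
Let $D=\sum_{\tau=-k}^{\rho+k}\nu_\tau$. Then for every lattice array $\bz$ on the levels $-k,\dots,\rho+k$,
\begin{equation}\label{local}
|\BP(\bz)-{\sf p}_k(\bz)|\le\frac C{\sigma^{D+1}}\Bigl(1+\frac{|\bz-\mu_+|}\sigma\Bigr)^{-p}.
\end{equation}
In particular, $\sum_\bz|\BP(\bz)-{\sf p}_k(\bz)|=O(1/\sigma)$, uniformly in the domain.

{\rm(ii)} Take a sequence of such domains with $h\to\infty$, and real numbers $A,B$ depending on the domain, with $B\to\infty$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] The array $(\bz-A)/B$ converges, in finite-dimensional distributions, to an array whose points on each level are almost surely distinct.
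\item[\rm(b)] The numbers $(\mu_\pm-A)/B$ converge in $\BR$, and the numbers $\sigma_\pm/B$ converge in $(0,\infty)$.
\end{itemize}
The limit law is then $\BQ_{r,\rho}$, with these four limits as parameters.
\end{theorem}

We call a limit as in (a) {\em non-degenerate}. For hexagons the criterion is explicit. It requires neither $\kappa<3$ nor the symmetry $m_1\sim n_2$ present in (\ref{scal}).

\begin{corollary}\label{cor:hex}
For a tileable hexagon with cuts,
\begin{equation}\label{hexpar}
\begin{aligned}
\mu_-&=\frac r2+\frac{cm_1}{b+m_1},&\sigma_-^2&=\frac{bcm_1(b+c+m_1)}{(b+m_1)^2(b+m_1+1)},\\
\mu_+&=N+\frac{\rho-r}2-\frac{cn_2}{b+n_2},\quad&\sigma_+^2&=\frac{bcn_2(b+c+n_2)}{(b+n_2)^2(b+n_2+1)}.
\end{aligned}
\end{equation}
Let $d\to\infty$ with $r,\rho$ fixed, and let $c/d$, $m_1/d$, $n_2/d$ converge in $(0,\infty)$. A non-degenerate limit exists if and only if
\begin{equation}\label{crit}
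d^{3/2}\Bigl(\frac1{b+m_1}+\frac1{b+n_2}+\frac1c-\frac1b\Bigr)
\end{equation}
converges in $\BR$. Every law $\BQ_{r,\rho}(\mu_\pm,\sigma_\pm)$ arises in this way.
\end{corollary}

\noindent{\em\underline{Remark 1}:} Different parameters give different laws, and $\sigma_-/\sigma_+$ is unchanged by rescaling. The universality class is therefore larger than the family $\Ltac$ by exactly one parameter. The continuous tacnode process has a similar asymmetric version \cite{FV}.

\medbreak
\noindent{\em\underline{Remark 2}:} The rate $1/\sigma$ cannot be improved in general, and the condition $N\le Kh$ cannot be omitted; examples are given at the end of Section \ref{sec:proof}. Domino tilings and the regime $r\to\infty$ of \cite{AvM4} are not treated here.

\medbreak
\noindent{\em\underline{Remark 3}:} We follow \cite{AG} in conditioning on the long side of a trapezoid and in using double dimers. That paper bounds the height fluctuations by $o(\sqrt N)$, by means of bulk universality. We replace this step by Proposition \ref{prop:conc}, which shows that smooth linear statistics fluctuate by $O(1)$ in every domain. As a by-product, Theorem \ref{th:GUE} extends the GUE-minor limit of \cite{AG} to domains of any topology, in local form and with a rate. For height fluctuations in polygons and in gluings of trapezoids, see \cite{Hu,BGG}.

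\section{Some background on necks and interlacing arrays}

Let $\ell=(\ell_1<\dots<\ell_n)$ have integer differences. A {\em pattern} with top row $\ell$ is a chain $\bx^{(1)}\prec\dots\prec\bx^{(n)}=\ell$, with $\bx^{(j)}\in(\BZ+\ell_1+\frac{n-j}2)^j$. These are Gelfand--Tsetlin patterns, and their number is
$$\dim\ell=\Delta_n(\ell)\Big/\prod_{j<n}j!\,.$$
For $k\le n$, let $f_k(\bx|\ell)$ be the number of chains $\bx=\bx^{(k)}\prec\dots\prec\bx^{(n)}=\ell$, divided by $\dim\ell$. In a uniform pattern, it is the probability of any given configuration of the first $k$ rows which ends with $\bx$.

\begin{lemma}\label{lem:exact}
In any tiling of $\bf P$, the dots in the neck satisfy (\ref{inter}). Let $\ell^\pm$ be the $n=h+r$ dots on $I_\pm$, and let $\BE^\circ$ refer to the uniform tiling of ${\bf P}^\circ$. For $1\le k\le h$ and every doubly interlacing lattice array $\bz$ on the levels $-k,\dots,\rho+k$,
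\begin{equation}\label{exact}
\BP(\bz)={\rm const}\cdot\BE^\circ\bigl[f_{r+k}(\bz^{(-k)}|\ell^-)\,f_{r+k}(\bz^{(\rho+k)}|\ell^+)\bigr].
\end{equation}
\end{lemma}

\begin{proof}
A column between two adjacent levels is a chain of triangles, whose vertical sides lie alternately on the left and on the right. Remove the triangles covered by blue tiles. The rest can be tiled if and only if each remaining run has even length, and the tiling is then unique. In $T_-$ the chain begins and ends with a left side, and in $T_+$ with a right side. In the strip it begins, from below, with a left side and ends with a right side. In each case the parity condition is exactly (\ref{inter}).

Conversely, a doubly interlacing lattice array whose extreme rows lie on $I_\pm$ stays inside the neck. Indeed, the range of a row shrinks by at least $\frac12$ at each end with every step towards the strip, and inside the strip $z_i^{(\tau+1)}\ge z_i^{(\tau)}+\frac12$. So, given $\ell^\pm$, the tilings of the neck are in bijection with these arrays. In the same way, the tilings of a prolonged trapezoid are in bijection with patterns.

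Let $W(\ell^-,\ell^+)$ count the tilings outside the neck which are compatible with $\ell^\pm$. Then $\BP(\bz)$ is proportional to
$$\sum_{\ell^-,\ell^+}W(\ell^-,\ell^+)\dim\ell^-\dim\ell^+\,f_{r+k}(\bz^{(-k)}|\ell^-)\,f_{r+k}(\bz^{(\rho+k)}|\ell^+).$$
The product $W\dim\ell^-\dim\ell^+$ counts the tilings of ${\bf P}^\circ$ with given $\ell^\pm$. In particular, ${\bf P}^\circ$ is tileable, and (\ref{exact}) follows.
\end{proof}

\section{Volume of truncated double cones}

We use three standard integration rules. Let $\phi_1,\dots,\phi_m$ have primitives $\Phi_1,\dots,\Phi_m$. By multilinearity and row operations,
\begin{align}
\int_{y_i<z_i<y_{i+1}}\det(\phi_j(z_i))\,d\bz&=\det\bigl(1,\Phi_1(y_i),\dots,\Phi_m(y_i)\bigr)_{1\le i\le m+1},\label{up}\\
\int_{y_{i-1}<z_i<y_i}\det(\phi_j(z_i))\,d\bz&=\det\bigl(\Phi_1(y_i),\dots,\Phi_m(y_i)\bigr)_{1\le i\le m}.\label{flat}
\end{align}
In (\ref{flat}) we take $y_0=-\infty$ and assume $\Phi_j(-\infty)=0$. The third rule is (\ref{flat}) with $y_m=+\infty$. Rule (\ref{up}) remains valid for a larger matrix with additional rows independent of $\bz$. These rows are kept, and receive a $0$ in the new column.

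Put $\BH^m(x)={\bf 1}_{x>0}\,x^{m-1}/(m-1)!$. The case $\tau_1\ge0$ of the next lemma is \cite[Lemma 3.1]{AvM2}.

\begin{lemma}\label{lem:vol}
Let $\tau_1<\tau_2$. Let $k_-$ and $k_+$ be the numbers of unit steps of $[\tau_1,\tau_2]$ lying to the left of $0$ and to the right of $\rho$. For almost all increasing $\bx\in\BR^{\nu_{\tau_1}}$ and $\by\in\BR^{\nu_{\tau_2}}$,
$$\Vol\CR(\tau_1,\bx;\tau_2,\by)=\left|\det\begin{pmatrix}
\bigl(\BH^{\tau_2-\tau_1}(y_i-x_j)\bigr)_{i,j}&\bigl(y_i^l/l!\bigr)_{i,\,0\le l<k_+}\\[1mm]
\bigl(x_j^l/l!\bigr)_{0\le l<k_-,\,j}&0\end{pmatrix}\right|.$$
\end{lemma}

\begin{proof}
We show that the volume equals the determinant up to a constant sign. For vectors of equal size, one has the classical identity ${\bf 1}_{\bx\prec\by}=\det({\bf 1}_{x_j<y_i})$ almost everywhere. Taking $x_1=-\infty$, or the last entry of $\by$ equal to $+\infty$, gives the other two kinds of interlacing. This proves the formula for a single step.

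In general, start with the leftmost step inside the strip. If there is none, start with a step having an endpoint where $\nu_\tau$ is minimal. Add the other steps inside the strip by (\ref{flat}). Then add the remaining steps to the right of the strip by (\ref{up}); each raises the index of $\BH$ and of the monomials in $\by$, and creates a column of ones. Finally, add the remaining steps on the left by the transpose of (\ref{up}), using the primitive $-\BH^{m+1}(y-x)$ of $x\mapsto\BH^m(y-x)$.
\end{proof}

\begin{lemma}\label{lem:marg}
The ${\sf p}_k$ are consistent probability densities, with marginals (\ref{joint}). The law $\BQ_{r,\rho}$ determines its four parameters.
\end{lemma}

\begin{proof}
The function $\Psi_{-m}/\Psi_0$ is a polynomial with leading term $(-x/\sigma^2)^m$. Hence $g_j(\bx;\mu,\sigma)=\pm\det(\Psi_{1-l}(x_i-\mu;\sigma))_{i,l\le j}$. Apply the third rule to $g_{j+1}$. The row at $+\infty$ is $(1,0,\dots,0)$, so
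\begin{equation}\label{down}
\int_{\bz\succ\by}g_{j+1}(\bz;\mu,\sigma)\,d\bz=g_j(\by;\mu,\sigma).
\end{equation}
This gives consistency.

Now take $k$ large and integrate out the levels below $\tau_1$, from left to right. Use (\ref{down}) up to level $0$, then (\ref{flat}) up to level $\rho$, and then (\ref{up}), stopping at $\tau_1$. The result is nonnegative, and therefore equals $F_{\tau_1}(\bx^1-\mu_-;\sigma_-)$. The map $(\tau,x)\mapsto(\rho-\tau,-x)$ preserves (\ref{inter}), so the levels above $\tau_L$ give $F_{\rho-\tau_L}(\mu_+-\bx^L;\sigma_+)$. The levels in between give the volumes.

It remains to check the normalization. Take $L=1$ and $\tau_1=0$. Both determinants have constant sign on increasing vectors, so by Andr\'eief's identity the total mass before division by $Z$ is
$$\Bigl|\det\Bigl(\int_\BR\Psi_{1-i}(x-\mu_-;\sigma_-)\Psi_{\rho+1-j}(\mu_+-x;\sigma_+)\,dx\Bigr)_{1\le i,j\le r}\Bigr|.$$
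Under convolution, the indices and the variances of the $\Psi$'s add. So this mass is $Z$, and in particular $Z>0$.

Finally, divide ${\sf p}_1$ by its two Vandermonde factors. On an open set, the logarithm of the quotient is a quadratic polynomial whose coefficients determine $\mu_\pm$ and $\sigma_\pm$.
\end{proof}

\section{Bounding the fluctuations by the KP equation}

Consider a uniform tiling of any tileable domain, or of an opened domain. A {\em terminal trapezoid} is a lattice trapezoid in it, with vertical parallel sides, $n\ge2$ columns and no slit inside, whose boundary can be crossed by tiles only through its long side $I$. The prolonged trapezoids of ${\bf P}^\circ$ are examples. Let $\ell_1<\dots<\ell_n$ be the dots on $I$, and put $P_f=\sum_if(\ell_i)$.

\begin{proposition}\label{prop:conc}
For every terminal trapezoid and every real $f\in C^1(I)$,
$$\BE\,e^{P_f-\BE P_f}\le\exp\bigl(\tfrac38|I|^2\|f'\|_\infty^2\bigr).$$
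\end{proposition}

For orthogonal polynomial ensembles, a variance bound of this kind follows from the Christoffel--Darboux formula; see \cite[Section 4]{Ha}. No such formula is at hand here. We combine instead two known facts: averages of Schur functions obey Pl\"ucker relations (compare \cite{BOS}), and dimer variances are sums over double-dimer loops.

\begin{proof}
Put the origin at the center of $I$, and write $P_m=\sum_i\ell_i^m$. Fix $t\in\BR$ and give each tiling the weight $e^{tP_f}$. This is a dimer measure, with weight $e^{tf(x)}$ on the dual edge crossing $I$ at $x$. In steps (i) and (ii), all expectations refer to this measure.

\medbreak\noindent{\bf(i) The KP identity.} We use \cite[Theorem 3]{Sp}. Let a bipartite graph be embedded in a disc, with all boundary vertices white, and with $n$ more black than white internal vertices. The theorem provides a real matrix $\Lambda$ with $n$ rows, and columns indexed by the boundary vertices in circular order. Its minor on the columns $J$ is the number of matchings which cover all internal vertices and exactly the boundary vertices in $J$.

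The complement of the trapezoid in the sphere is a disc. Apply the theorem to the dual graph there, with a boundary vertex at the midpoint of each unit edge of $I$. The trapezoid itself has $\dim\ell$ tilings. After absorbing $e^{tf(x)}$ into column $x$ of $\Lambda$, we find that the law of $\ell$ is proportional to $\Delta_n(\ell)\det(\Lambda_{j,\ell_i})$.

Let $s_\lambda$ be the Schur polynomial. By the Cauchy--Binet formula,
$$\BE s_\lambda(\ell)={\rm const}\cdot\det\Bigl(\sum_x\Lambda_{j,x}\,x^{\lambda_i+n-i}\Bigr)_{1\le i,j\le n},$$
with a constant independent of $\lambda$. These are maximal minors of one matrix, whose columns are indexed by the exponent of $x$. Keep the columns $0,\dots,n-3$ and choose two among $n-2,n-1,n,n+1$. The three-term Pl\"ucker relation gives
$$\BE s_{(2,2)}-\BE s_{(2,1)}\,\BE s_{(1)}+\BE s_{(2)}\,\BE s_{(1,1)}=0.$$
Substitute $s_{(1)}=P_1$, $2s_{(2)}=P_1^2+P_2$, $2s_{(1,1)}=P_1^2-P_2$, $3s_{(2,1)}=P_1^3-P_3$ and $12s_{(2,2)}=P_1^4+3P_2^2-4P_1P_3$. The result is
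\begin{equation}\label{KP}
\BE(P_1-\BE P_1)^4+3(\Var P_1)^2+3\Var P_2=4\Cov(P_1,P_3).
\end{equation}
This is the KP equation for the tau function $\BE\exp\sum_mt_mP_m$, at the origin. The first term is at least $(\Var P_1)^2$, so
\begin{equation}\label{KPineq}
(\Var P_1)^2\le\Cov(P_1,P_3).
\end{equation}

\medbreak\noindent{\bf(ii) Comparison of variances.} We claim that for every $\phi\in C^1(I)$,
\begin{equation}\label{comp}
\Var P_\phi\le\|\phi'\|_\infty^2\Var P_1 .
\end{equation}
Superimpose two independent tilings, viewed as perfect matchings. Their union consists of doubled edges and disjoint simple loops. Given the union, each loop is split between the two matchings in one of two ways, independently and with equal probabilities.

The ends of $I$ are joined by the other sides of the trapezoid, which no loop crosses. So a loop $\gamma$ crosses $I$ at an even number of points $y_1<\dots<y_{2m}$, and by the Jordan curve theorem the directions of crossing alternate. All dual edges across $I$ have their endpoint of one given color inside the trapezoid. Hence the $y_i$ are alternately dots of one tiling and of the other. Put $J_\gamma=\bigcup_i[y_{2i-1},y_{2i}]$. The difference of the two values of $P_\phi$ is then $\sum_\gamma\pm\int_{J_\gamma}\phi'$, with independent fair signs. Therefore
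$$2\Var P_\phi=\BE\sum_\gamma\Bigl(\int_{J_\gamma}\phi'\Bigr)^2\le\|\phi'\|_\infty^2\,\BE\sum_\gamma|J_\gamma|^2=2\|\phi'\|_\infty^2\Var P_1 .$$

\medbreak\noindent{\bf(iii) Conclusion.} By (\ref{comp}) with $\phi=x^3$ and the Cauchy--Schwarz inequality, $\Cov(P_1,P_3)\le\frac34|I|^2\Var P_1$. So (\ref{KPineq}) gives $\Var P_1\le\frac34|I|^2$, and (\ref{comp}) then gives $\Var P_f\le\frac34|I|^2\|f'\|_\infty^2$. This holds for every $t$. The last variance is the second derivative at $t$ of the logarithmic moment generating function of $P_f$ under the uniform measure. Integrating twice proves the proposition.
\end{proof}

\section{A local limit theorem for trapezoids}

We first fix the top row $\ell$, with $n\ge2$ and $\ell_n-\ell_1\le Kn$. Constants denoted by $C$, or implied by $O$, depend only on $K$, $k$ and $p$. Let $X$ be the first row of a uniform pattern. Put $\omega(z)=2\sinh(z/2)$ and
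\begin{equation}\label{rec}
S_0(z)=\BE e^{zX},\qquad S_{j+1}=\omega'S_j+\frac{\omega S_j'}{n-1-j}\quad(0\le j\le n-2).
\end{equation}
The next lemma is a form of the determinantal formula of Gorin and Panova \cite{GP}.

\begin{lemma}\label{lem:det}
For $1\le k\le n$,
\begin{equation}\label{det}
\sum_\bx f_k(\bx|\ell)\det(e^{z_jx_i})_{1\le i,j\le k}=\det\bigl(\omega(z_j)^{i-1}S_{k-i}(z_j)\bigr)_{1\le i,j\le k}.
\end{equation}
The mean and the variance of $X$ are
\begin{equation}\label{Ms}
M=\frac1n\sum_i\ell_i,\qquad s=\frac1{n(n+1)}\sum_i(\ell_i-M)^2-\frac{n-1}{12}.
\end{equation}
\end{lemma}

\begin{proof}
Apply the branching rule from $U(n)$ to $U(k)$ to Weyl's character $\det(e^{z_j\ell_i})/\prod_{i<j}\omega(z_j-z_i)$, letting $z_{k+1},\dots,z_n\to0$. It shows that the left side of (\ref{det}) is a constant multiple of
$$\det\bigl(1,\ell_i,\dots,\ell_i^{n-k-1},e^{z_1\ell_i},\dots,e^{z_k\ell_i}\bigr)_{1\le i\le n}\prod_{j=1}^k\omega(z_j)^{k-n}.$$
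Let $\Pi(y)=\prod_i(y-\ell_i)$ and $G(z)=\sum_ie^{z\ell_i}/\Pi'(\ell_i)$. Multiply the matrix on the left by the invertible matrix $(\ell_i^l/\Pi'(\ell_i))_{0\le l<n,\,i}$. Since $\sum_i\ell_i^m/\Pi'(\ell_i)=0$ for $m<n-1$, the determinant is a constant multiple of $\det(G^{(l)}(z_j))_{0\le l<k,\,j}$.

The case $k=1$ shows that $G$ is proportional to $\omega^{n-1}S_0$. By (\ref{rec}), $G^{(l)}$ is then proportional to $\omega^{n-1-l}S_l$. This proves (\ref{det}) up to a constant. Both sides have lowest-order term $\Delta_k(z)$, because $\sum_\bx f_k(\bx|\ell)\dim\bx=1$ and $S_l(0)=1$.

For (\ref{Ms}), translate $\ell$ so that $\sum\ell_i=0$. Then $(n-1)!\,G(z)=z^{n-1}\bigl(1+\frac{\sum\ell_i^2}{2n(n+1)}z^2+\dots\bigr)$ and $\omega^{n-1}=z^{n-1}\bigl(1+\frac{n-1}{24}z^2+\dots\bigr)$, and it suffices to divide.
\end{proof}

\begin{lemma}\label{lem:bin}
Let $a_j=\ell_{j+1}-\ell_j-1$. Let $(D_1,\dots,D_n)$ be uniform on the simplex $D_i\ge0$, $\sum D_i=1$, and put $U_j=D_{j+1}+\dots+D_n$. Then $X$ has the law of
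$$\ell_1+\tfrac{n-1}2+\sum_{j=1}^{n-1}\Bin(a_j,U_j),$$
where the binomial variables are independent given the $D_i$.
\end{lemma}

\begin{proof}
Let $V$ be the representation of $U(n)$ with highest weight $\lambda_i=a_1+\dots+a_{n-i}$, and let ${\bf e}$ be a unit highest weight vector. Classically, $\langle V(g){\bf e},{\bf e}\rangle=\prod_{i<n}(\det g_{[i]})^{a_{n-i}}$, where $g_{[i]}$ is the upper left $i\times i$ block. By Schur's lemma, the normalized character is the average of this function over the conjugacy class of $g$.

At $g={\rm diag}(u,1,\dots,1)$, the normalized character is the generating function of $X-\ell_1-\frac{n-1}2$. A random conjugate of $g$ is $1+(u-1)\zeta\zeta^*$, with $\zeta$ uniform on the unit sphere of $\mathbb C^n$. The numbers $D_{n+1-i}=|\zeta_i|^2$ are uniform on the simplex, and the $i$-th block has determinant $1+(u-1)U_{n-i}$. So the generating function is $\BE\prod_j(1-U_j+uU_j)^{a_j}$.
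\end{proof}

Set $v=\sqrt{1+s}$. Call a function of $w$ {\em negligible} if it is $O(v^{-1}(1+|w|)^{-p})$ for every $p$.

\begin{lemma}\label{lem:one}
We have $v^2\le Cn$. There is $\delta=\delta(K)\in(0,\frac12]$ such that, when $M=0$, the function $S_0(w/v)-e^{w^2/2}$ is negligible on $|\re w|\le2\delta$, $|\im w|\le4v$.
\end{lemma}

\begin{proof}
{\bf(i) Moments.} In the notation of Lemma \ref{lem:bin}, put
$$Y=\sum a_j(U_j-\BE U_j),\quad R=\sum a_j|U_j-\BE U_j|,\quad Q=\sum a_jU_j(1-U_j),$$
and $q=\BE Q$. The variable $U_j$ has the law ${\rm Beta}(n-j,j)$, so $\BE U_j(1-U_j)=n\Var U_j$. Since $\sum a_j\le Kn$, the Cauchy--Schwarz inequality gives $\sum a_j(\Var U_j)^{1/2}\le\sqrt{Kq}$. As $s=q+\BE Y^2$ and $q\le Kn/4$, we get
$$q\le s\le(1+K)q,\qquad v^2\le Cn.$$
The density of $U_j$ is log-concave, so Borell's lemma \cite{Bo} gives $\|U_j-\BE U_j\|_m\le Cm(\Var U_j)^{1/2}$ for all $m\ge1$. Hence $\|R\|_m\le Cmv$, and so $\BE e^{R/(Cv)}\le2$. Moreover $|Y|\le R$, and $|Q-q|\le R+\BE R$ because $u(1-u)$ is $1$-Lipschitz on $[0,1]$.

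\medbreak\noindent{\bf(ii) The binomial part.} Write $z=w/v$ and $\phi_u(z)=e^{-uz}(1-u+ue^z)$. By Lemma \ref{lem:bin},
$$S_0(z)=\BE\bigl[e^{zY}J(z)\bigr],\qquad J(z):=\prod_j\phi_{U_j}(z)^{a_j}.$$
For real $\alpha,\vartheta$, one has
$$(\log\phi_u)''(z)=\frac{u(1-u)e^z}{(1-u+ue^z)^2},\qquad
\Bigl|\frac{\phi_u(\alpha+\I\vartheta)}{\phi_u(\alpha)}\Bigr|^2=1-2(1-\cos\vartheta)(\log\phi_u)''(\alpha).$$
For $|\alpha|\le1$, the number $(\log\phi_u)''(\alpha)$ lies between $e^{-1}u(1-u)$ and $eu(1-u)$. For $|\vartheta|\le4$, one has $1-\cos\vartheta\ge\vartheta^2/10$. Therefore, in our range of $z$,
\begin{equation}\label{J}
\begin{aligned}
|J(z)|&\le\exp\bigl(2Q(\re z)^2-\tfrac1{30}Q(\im z)^2\bigr),\\
J(z)&=\exp\bigl(\tfrac12Qz^2+O(Q|z|^3)\bigr)\qquad\mbox{if }|z|\le\tfrac12 .
\end{aligned}
\end{equation}
In particular, $|e^{zY}J(z)|$ and $|e^{zY}|$ are at most $Ce^{10\delta R/v}$, which is bounded in $L^4$ for small $\delta$. If $s\le1$, then $v$ and $w$ are bounded, and this proves the lemma. So assume $s>1$; then $v^2/C\le q\le v^2$.

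The event $|Q-q|>q/2$ has probability $O(v^{-p})$ for every $p$, by (i). Since $1+|w|\le6v$, its contributions to $\BE[e^{zY}J(z)]$ and to $\BE[e^{zY}e^{qz^2/2}]$ are negligible, by the Cauchy--Schwarz inequality. Off this event, $|J(z)|$ and $|e^{qz^2/2}|$ are at most $Ce^{-|w|^2/C}$, and
$$|J(z)-e^{qz^2/2}|\le C\bigl(Q|z|^3+|Q-q||z|^2\bigr)e^{-|w|^2/C}.$$
For $|z|\le\frac12$ this follows from (\ref{J}) and the inequality
\begin{equation}\label{exp}
|e^y-e^{y'}|\le|y-y'|\max(|e^y|,|e^{y'}|).
\end{equation}
For $|z|>\frac12$ it holds because $Q|z|^3\ge1/C$. Since $\|Q-q\|_2\le Cv$, we conclude that
\begin{equation}\label{step2}
S_0(z)-e^{qz^2/2}\,\BE e^{zY}\quad\mbox{is negligible.}
\end{equation}

\medbreak\noindent{\bf(iii) The variable $Y$.} We can write $Y=\sum t_iD_i$, with $\sum t_i=0$ and $|t_i|\le Kn$. Let $\Gamma$ be an independent Gamma variable with parameter $n$, and put $\widetilde Y=\Gamma Y/n$. The $\Gamma D_i$ are independent standard exponentials, and $\BE\widetilde Y^2=(1+\frac1n)\BE Y^2=v^2-q+O(1)$. Hence, for all complex $z$ with $|z|\le1/(2K)$,
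\begin{equation}\label{Yt}
\BE e^{z\widetilde Y}=\prod_i(1-zt_i/n)^{-1}=\exp\bigl(\tfrac12(v^2-q)z^2+O(|z|^2+v^2|z|^3)\bigr).
\end{equation}
In particular $\BE e^{|\widetilde Y|/(2Kv)}\le C$. For small $\delta$, (\ref{exp}) and H\"older's inequality now give
$$|\BE e^{zY}-\BE e^{z\widetilde Y}|\le C|z|\,\|\Gamma/n-1\|_2\|Y\|_4\le C|w|/\sqrt n\le C|w|/v.$$
Together with (\ref{Yt}) and (\ref{exp}), this yields
$$\BE e^{zY}=e^{(v^2-q)z^2/2}+O\bigl((1+|w|)^3/v\bigr).$$
For $|z|>1/(2K)$ the same estimate holds because both terms are bounded. Multiply by $e^{qz^2/2}=O(e^{-|w|^2/C})$ and use (\ref{step2}).
\end{proof}

\begin{proposition}\label{prop:llt}
Let $\mu\in\BR$, $\sigma\ge1$ and $\varepsilon=|M-\mu|+|v-\sigma|$. For $1\le k\le n$, $p\ge1$ and all increasing $\bx$ in the lattice of row $k$,
$$|f_k(\bx|\ell)-g_k(\bx;\mu,\sigma)|\le\frac{C(1+\varepsilon)^C}{\sigma^{k(k+1)/2+1}}\Bigl(1+\frac{|\bx-\mu|}\sigma\Bigr)^{-p}.$$
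\end{proposition}

\begin{proof}
Translate so that $M=0$. On the rectangle of Lemma \ref{lem:one}, we have $\omega'(w/v)=1+O(|w|/v)$ and $v\omega(w/v)=w+O(|w|^2/v)$. For $j\le k-2$, we also have $1/(n-1-j)\le k/n\le C/v$. By Cauchy's estimate, the derivative of a negligible holomorphic function is negligible on a rectangle smaller by $\delta/k$ on each side. So (\ref{rec}) and induction show that, for $1\le i\le k$,
$$E_i(w):=\bigl(v\omega(w/v)\bigr)^{i-1}S_{k-i}(w/v)=w^{i-1}e^{w^2/2}+\mbox{negligible}$$
on $|\re w|\le\delta$, $|\im w|\le\pi v$.

Fourier inversion in (\ref{det}), where the real part of each $z_j$ may be chosen freely, gives
$$v^{k(k+1)/2}f_k(\bx|\ell)=\det\bigl(\psi_i(x_j/v)\bigr),\qquad
\psi_i(u)=\int_{\alpha-\I\pi v}^{\alpha+\I\pi v}E_i(w)e^{-wu}\frac{dw}{2\pi\I}.$$
We choose $\alpha=\delta$ for $u\ge0$, and $\alpha=-\delta$ for $u<0$. Then
$$\psi_i(u)=\Bigl(-\frac d{du}\Bigr)^{i-1}\frac{e^{-u^2/2}}{\sqrt{2\pi}}+O\bigl(v^{-1}e^{-\delta|u|}\bigr).$$
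The determinant of the main terms is $g_k(\bx/v;0,1)=v^{k(k+1)/2}g_k(\bx;0,v)$. This proves the proposition for $(\mu,\sigma)=(M,v)$.

In general, let $(\mu',\sigma')$ run along the segment from $(M,v)$ to $(\mu,\sigma)$. Since $\sigma,\sigma'\ge1$, the ratios $\sigma/\sigma'$ and $\sigma'/\sigma$ are at most $1+\varepsilon$, and
$$1+|\bx-\mu|/\sigma\le C(1+\varepsilon)\bigl(1+|\bx-\mu'|/\sigma'\bigr).$$
The derivatives of $g_k(\bx;\mu',\sigma')$ in $\mu'$ and $\sigma'$ are $O\bigl((\sigma')^{-k(k+1)/2-1}(1+|\bx-\mu'|/\sigma')^{-p}\bigr)$. Integration along the segment finishes the proof.
\end{proof}

We now let $\ell$ be random.

\begin{theorem}\label{th:GUE}
Consider a terminal trapezoid with $|I|\le Kn$. Let $X$ be the dot next to its short side, and put $\mu=\BE X$ and $\sigma^2=\max(1,\Var X)$. Then $\varepsilon=|M(\ell)-\mu|+|v(\ell)-\sigma|$ satisfies $\|\varepsilon\|_p\le C$ for every $p$. For $k\le n$, an interlacing lattice configuration $\bx^{(1)}\prec\dots\prec\bx^{(k)}$ of the first $k$ rows has probability
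$$g_k(\bx^{(k)};\mu,\sigma)+O\Bigl(\sigma^{-k(k+1)/2-1}\bigl(1+|\bx^{(k)}-\mu|/\sigma\bigr)^{-p}\Bigr).$$
\end{theorem}

\begin{proof}
Put the origin at the center of $I$. Proposition \ref{prop:conc}, applied to $f=\pm x/|I|$ and $f=\pm x^2/|I|^2$, gives $\|P_1-\BE P_1\|_p\le Cn$ and $\|P_2-\BE P_2\|_p\le Cn^2$. Given $\ell$, the pattern is uniform, so $\mu=\BE M$ and $\Var X=\BE s+\Var M$. By (\ref{Ms}),
$$M=\frac{P_1}n,\qquad s=\frac{P_2}{n(n+1)}-\frac{M^2}{n+1}-\frac{n-1}{12}.$$
Since $|M^2-\mu^2|\le|I||M-\mu|$, we obtain $\|M-\mu\|_p+\|s-\BE s\|_p\le C$. Thus $\sigma^2=\BE s+O(1)$, and $|v-\sigma|\le|v^2-\sigma^2|$ is bounded in $L^p$. Now average Proposition \ref{prop:llt} over $\ell$.
\end{proof}

On interlacing arrays, $g_k(\bx^{(k)};0,1)$ is the density of the GUE-minor process \cite{Ba}. So the rows $(\bx^{(j)}-\mu)/\sigma$ are always tight, and they converge to this process whenever $\sigma\to\infty$.

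\section{Proof of the main Theorems \ref{th:joint} and \ref{th:univ}}\label{sec:proof}

\noindent{\em Proof of Theorem \ref{th:univ}(i):} Constants may now depend on $r$ and $\rho$ as well, and we may assume $p>D$. Since $\sigma\le N\le Kh$, a large $\sigma$ ensures $h>k$; it also ensures $\sigma_-\ge1$. The prolonged trapezoids of ${\bf P}^\circ$ are terminal, with $n=h+r$ columns and $|I_\pm|\le N+h\le(K+1)n$.

Put $j=r+k$ and $\bu=(\bz-\mu_+)/\sigma$. Let $\widehat{\sf p}_k$ and $\widehat Z$ correspond to the rescaled parameters
$$\widehat\mu_-=(\mu_--\mu_+)/\sigma,\qquad\widehat\sigma_-=\sigma_-/\sigma,\qquad\widehat\mu_+=0,\qquad\widehat\sigma_+=1,$$
so that ${\sf p}_k(\bz)=\sigma^{-D}\widehat{\sf p}_k(\bu)$. These parameters range over a compact set, on which $\widehat Z$ is continuous and positive.

Apply Proposition \ref{prop:llt} to both factors in (\ref{exact}), with the parameters $(\mu_\pm,\sigma_\pm)$. The two variables $\varepsilon_\pm$ may be dependent, but $\BE^\circ[(1+\varepsilon_-)^C(1+\varepsilon_+)^C]$ is bounded by Theorem \ref{th:GUE} and the Cauchy--Schwarz inequality. By interlacing, $|\bu|\le C(|\bu^{(-k)}|+|\bu^{(\rho+k)}|)$. Hence, for doubly interlacing $\bz$,
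\begin{equation}\label{num}
\sigma^{j(j+1)}\,\BE^\circ\bigl[f_j(\bz^{(-k)}|\ell^-)f_j(\bz^{(\rho+k)}|\ell^+)\bigr]
=\widehat Z\,\widehat{\sf p}_k(\bu)+O\bigl(\sigma^{-1}(1+|\bu|)^{-p}\bigr).
\end{equation}

The function $\widehat{\sf p}_k$ is a polynomial times a Gaussian in the extreme rows, restricted to a fixed polyhedral cone. On this cone, it decays rapidly together with its gradient. Its Riemann sum with mesh $1/\sigma$ is therefore $1+O(1/\sigma)$: the cubes inside the cone give an error $O(1/\sigma)$, and so do the cubes meeting its boundary. Thus the sum of (\ref{num}) over all doubly interlacing lattice arrays is $\sigma^D(\widehat Z+O(1/\sigma))$. By (\ref{exact}), $\BP(\bz)$ is the quotient of (\ref{num}) by this sum. This proves (\ref{local}).\qed

\noindent{\em Proof of Theorem \ref{th:univ}(ii):} Under (b), part (i) applies with a larger $K$, and gives convergence to the stated law. This law has densities, so (a) holds.

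For the converse, we couple a tiling with law $\BP$ and a uniform tiling of ${\bf P}^\circ$. Each induces a matching of the dual graph of $\bf P$ with the strip removed. This matching leaves $2r$ vertices next to the strip unmatched, and it is uniform given these vertices. Take the two matchings independent. Their union consists of doubled edges, loops, and at most $2r$ paths ending next to the strip. Condition on the two sets of unmatched vertices and on the paths. On the remaining vertices we then have two uniform perfect matchings of the same graph. Replace the second by a copy of the first. Both marginal laws are preserved, and the matchings now differ only along the paths.

Each path can be closed up to a Jordan curve within the strip. So for $1\le k\le h$, it crosses level $-k$ of the neck in alternating directions, that is, alternately at dots of one tiling and of the other. Consequently, on this level the numbers of dots below any point differ by at most $2r$. Take $k=3r+2$, so that there are $4r+2$ dots. Call them $z_i$ for $\bf P$ and $z_i^\circ$ for ${\bf P}^\circ$. Then
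\begin{equation}\label{sandwich}
z_1^\circ\le z_{2r+1}<z_{2r+2}\le z^\circ_{4r+2},\qquad z_1\le z^\circ_{2r+1}<z^\circ_{2r+2}\le z_{4r+2}.
\end{equation}

Assume (a). By Theorem \ref{th:GUE}, the variables $(z_i^\circ-\mu_-)/\max(1,\sigma_-)$ are tight. On the other hand, $(z_{2r+2}-z_{2r+1})/B$ has an almost surely positive limit in law. The first chain in (\ref{sandwich}) thus gives $B=O(1+\sigma_-)$. In particular $\sigma_-\to\infty$, so $(z^\circ_{2r+2}-z^\circ_{2r+1})/\sigma_-$ converges in law to a GUE eigenvalue gap. The second chain then gives $\sigma_-=O(B)$. It also shows that $(z^\circ_{2r+1}-A)/B$ is tight, whence $\mu_--A=O(B)$. The same argument applies to $\mu_+$ and $\sigma_+$.

So the four ratios in (b) eventually stay in a compact subset of $\BR^2\times(0,\infty)^2$. Along any convergent subsequence, the limit law is the corresponding $\BQ_{r,\rho}$. By Lemma \ref{lem:marg} this law determines its parameters, so all subsequential limits agree. This is (b).\qed

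\noindent{\em Proof of Corollary \ref{cor:hex}:} Opening the neck prolongs the oblique side of each cut from length $d$ to $d+r=b$. So ${\bf P}^\circ$ consists of two ordinary hexagons, with sides $b,c,m_1$ and $b,c,n_2$. Adding two frozen triangles turns the first into a trapezoid with $b+m_1$ columns. Its row $\ell$ consists, from below, of $b$ consecutive dots, $c$ holes and $m_1$ consecutive dots. By Lemma \ref{lem:bin}, the dot in (\ref{param}) has the law of
\begin{equation}\label{bb}
\tfrac r2+\Bin(c,U),\qquad U\sim{\rm Beta}(m_1,b).
\end{equation}
This gives $\mu_-$ and $\sigma_-^2$. The map $(\tau,x)\mapsto(\rho-\tau,N+\frac\rho2-x)$ gives $\mu_+$ and $\sigma_+^2$.

Let $\kappa=\lim c/d$, $t_-=\lim b/(b+m_1)$ and $t_+=\lim b/(b+n_2)$. The ratio $N/h$ is bounded, and (\ref{hexpar}) yields
$$\frac{\sigma_\pm^2}d\to\kappa t_\pm(1-t_\pm)(1+\kappa t_\pm),$$
$$\mu_+-\mu_-=bc\Bigl(\frac1{b+m_1}+\frac1{b+n_2}+\frac1c-\frac1b\Bigr)+\frac\rho2-r.$$
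The criterion (\ref{crit}) now follows from Theorem \ref{th:univ}(ii).

Finally, fix any $\kappa>1$. The domains are then tileable for large $d$, since $b,c\ge d$; see \cite[Section 3]{AvM4}. The criterion forces $t_-+t_+=1-1/\kappa$. As $t_-$ runs through $(0,1-1/\kappa)$, the limit of $\sigma_-/\sigma_+$ takes every positive value. Changing $m_1$ by $O(\sqrt d)$ gives any prescribed limit of $(\mu_+-\mu_-)/\sigma_+$. The choice of $A$ and $B$ accounts for the other two parameters.\qed

\noindent{\em Proof of Theorem \ref{th:joint}:} By Lemma \ref{lem:marg}, only the identification with $\Ltac$ remains. In the scaling (\ref{scal}), put $B=\frac{\kappa+1}a\sqrt d$ and $A=\frac{N+1}2-\frac12\beta_2B$, so that $(x-A)/B=-\theta/2$. Expanding (\ref{hexpar}) gives
$$\mu_-=\tfrac N2+\tfrac12\beta_1B+O(1),\qquad\mu_+=\tfrac N2-\tfrac12\beta_2B+O(1),\qquad\sigma_\pm^2/B^2\to\tfrac12 .$$
So the limiting parameters are those stated in the theorem.

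Spread each rescaled array uniformly over its lattice cell. By (\ref{local}), the resulting densities converge in $L^1$ to those of $\BQ_{r,\rho}$. Each level carries a fixed number of dots, so all correlation functions converge in $L^1$ as well. By Proposition \ref{prop:AJvM}, they converge pointwise to the determinants of $\Ltac$, in the variable $\theta$. The two limits agree almost everywhere.\qed

\noindent{\em The examples for Remark 2:} Take $r=0$ and $k=1$ in the scaling (\ref{scal}). The dot $z^{(-1)}$ then has the law (\ref{bb}), whose third central moment is
$$\sigma_-^2\,\frac{(b-m_1)(b+m_1+2c)}{(b+m_1)(b+m_1+2)} .$$
Put $u=(z^{(-1)}-\mu_-)/\sigma_-$. Then $|\sum_\bz u^3\,\BP(\bz)|\ge1/(C\sigma)$, whereas $\sum_\bz u^3{\sf p}_1(\bz)=O(\sigma^{-2})$ by Poisson summation. By (\ref{local}), the terms with $|u|>T$ contribute at most $C/(T\sigma)$ to the difference. Fixing a large $T$, we get $\sum_\bz|\BP(\bz)-{\sf p}_1(\bz)|\ge1/(C'\sigma)$.

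Next take $r=0$, $d_\pm=0$ and $N=h^2$. Attach single triangles to $I_\pm$, so as to force on both sides $a_{h-1}=h^2$ and all other $a_j=0$. Then $\mu_+-\mu_-=\rho/2$ and $\sigma_-=\sigma_+\sim h$. But by Lemma \ref{lem:bin}, $z^{(-1)}/h$ converges to an exponential variable, not to a Gaussian one. So Theorem \ref{th:univ}(i) fails without a bound on $N/h$.

\end{document}
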